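\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk*}{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand\Om{\Omega}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\bG{\mathbf G}
\newcommand\op{\mathcal}
\newcommand\Fix{\operatorname{Fix}^{ho}}
\newcommand\Mod{\mathbf{Mod}}
\newcommand\Fun{\operatorname{Fun}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}
\title[Periodicity for homotopy coincidence spaces]{Periodicity for the cohomology algebras of homotopy coincidence spaces and of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
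We prove a periodicity theorem for the mod $\ell$ cohomology algebras of homotopy coincidence spaces. Let $Y$ be a simply connected space whose loop space homology vanishes above degree $d$, and let $\sigma$ be a self-map of $Y$ that acts trivially on this homology. If $n>d$ is a power of $\ell$, then composing one of two maps $X\to Y$ with $\sigma^n$ does not change the cohomology algebra of their homotopy coincidence space.

It follows that, for every connected reductive group $\bG$, the mod $\ell$ cohomology ring of $\bG(\F_q)$ depends only on the residue of $q$ modulo an explicit power of $\ell$, of the order of $\dim\bG$. For the residue $1$, it is the cohomology ring of the free loop space of $BG$. This proves the multiplicative form of Tezuka's conjecture in that range, and one more factor of $\ell$ gives compatibility with the Steenrod operations. We show that the exponent in our congruence is optimal up to a factor of two and a bounded error.
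\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Free loop spaces and finite groups of Lie type are instances of one construction. The \emph{homotopy coincidence space} of two maps $g,h:X\to Y$ is
$$\op E_{g,h}=\big\{(x,\lambda)\in X\times Y^{[0,1]}\mid \lambda(0)=g(x),\ \lambda(1)=h(x)\big\}.$$
For a self-map $\beta$ of $Y$, put $\Fix(\beta)=\op E_{Id,\beta}$, so that $\Fix(Id)$ is the free loop space $\op LY$. Let $\bG$ be a split connected reductive group with compact form $G$, and let $q$ be a prime power prime to $\ell$. If $Y$ is the $\ell$-completion of $BG$ and $\psi^q$ is the unstable Adams operation, then $\Fix(\psi^q)$ is the $\ell$-completion of $B\bG(\F_q)$ \cite{friedlander}.

In \cite{hps} Hess, Parent and Scott modelled the comultiplicative structure of $H_*\op E_{g,h}$ by the coHochschild complex, and pointed to the spaces $\Fix(\psi^q)$ as a case of interest. The central question about this case goes back to Tezuka \cite{tezuka}. Put $\hat\ell=\ell$ if $\ell$ is odd, and $\hat\ell=4$ if $\ell=2$. Tezuka's conjecture predicts a ring isomorphism
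$$H^*(B\bG(\F_q);\F_\ell)\cong H^*(\op LBG;\F_\ell)\qquad\text{when } q\equiv1\bmod\hat\ell .$$
It was posed for simply connected groups and is considered for general $\bG$ in \cite{kameko,gl}. At the torsion primes of $G$, neither side is known in general.

In this article we prove that the ring isomorphism exists for every $\bG$, under a stronger congruence. This is one case of a periodicity that holds for all $q$.

\begin{thm*}[Theorem \ref{thm:lie}]
Let $n$ be a power of $\ell$ such that $n>\dim G$. The $H^*(BG;\F_\ell)$-algebra $H^*(B\bG(\F_q);\F_\ell)$ depends, up to isomorphism, only on $q$ modulo $\hat\ell n$. If $q\equiv1\bmod\hat\ell n$, then it is isomorphic to $H^*(\op LBG;\F_\ell)$. If the congruences hold modulo $\hat\ell\ell n$, then the isomorphisms can be chosen to commute with the Steenrod operations.
\end{thm*}

The periodicity holds for twisted groups as well. More generally, the homotopy fixed point spaces of all self-equivalences of a connected $\ell$-compact group have only finitely many cohomology algebras among them (Corollary \ref{cor:finite}).

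We deduce these results from a theorem on arbitrary homotopy coincidence spaces (Theorem \ref{thm:period}). Its proof takes place in a small chain coalgebra, the minimal bar construction on $H_*\Om Y$. A self-map of $Y$ that is trivial on $H_*\Om Y$ acts unipotently on this coalgebra. The identity $\alpha^n-1=(\alpha-1)^n$, valid when $n$ is a power of $\ell$, then shows that it has finite order (Proposition \ref{prop:minimal}). The same identity applies to the bimodule that encodes the diagonal of $Y$ (Proposition \ref{prop:module}), and this is what controls products and Steenrod operations.

We also show that the congruence has to depend on $G$, and we determine the dependence for the additive problem up to a bounded error.

\begin{thm*}[Theorems \ref{thm:additive} and \ref{thm:lower}]
Suppose that $q\equiv1\bmod\hat\ell$, and let $\ell^k$ be the largest power of $\ell$ dividing $q-1$.
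\begin{enumerate}
\item If $\ell^{k+1}/\hat\ell>\operatorname{rank}G$, then $H^*(B\bG(\F_q);\F_\ell)$ and $H^*(\op LBG;\F_\ell)$ are isomorphic $H^*(BG;\F_\ell)$-modules.
\item If $\bG=SL_{\ell^a}/\mu_\ell$ with $a\geq k+2$, then their Poincar\'e series differ.
\end{enumerate}
\end{thm*}

Thus the least $k$ that works for all groups of rank at most $r$ is $\log_\ell r+O(1)$ for the additive comparison. Since $\dim G\leq4r^2$, it lies between $\log_\ell r-O(1)$ and $2\log_\ell r+O(1)$ for the comparison of rings. We do not close this last gap. The proof of part (2) is given in the appendix.

\begin{rmk*}
Ring isomorphisms were previously obtained by calculation, for particular groups or when $H^*(BG;\F_\ell)$ is polynomial; see \cite{quillen-gl,kk} and the references in \cite{gl}. For general $G$, Kameko \cite{kameko} obtained an additive isomorphism when $q$ is a suitable power of the characteristic. The closest earlier work is that of Grodal and Lahtinen \cite{gl}. For $G$ semisimple and $q-1$ sufficiently divisible by $\ell$, they construct an isomorphism of $H^*(BG;\F_\ell)$-modules, which is multiplicative on the graded algebras associated to the Serre filtrations. They leave open the comparison of the rings themselves. Replacing a self-map by a suitable iterate, and letting loops act on twisted loops, are both ideas found in their work.
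\end{rmk*}

\begin{rmk*}
Broto, M\o ller and Oliver \cite{bmo} proved that the $\ell$-completion of $B\bG(\F_q)$ depends only on the closed subgroup of $\Z_\ell^\times$ generated by $q$. This leaves infinitely many homotopy types for each nontrivial $\bG$. Our isomorphisms relate different homotopy types, and in general they do not come from equivalences of cochain algebras (Example \ref{ex:circle}).
\end{rmk*}

\subsection*{Notation and conventions}
\begin{itemize}
\item We fix a prime $\ell$ and write $\F=\F_\ell$. Chains, homology and cohomology have coefficients in $\F$ unless otherwise indicated.
\item Chain algebras and chain coalgebras are non-negatively graded. Signs follow the Koszul rule, $s$ denotes suspension, and a bar denotes an augmentation ideal.
\item The cobar construction on a connected chain coalgebra $C$ is $\Om C$. A twisting cochain $t:C\to R$ satisfies $dt+td+t\cup t=0$, and $\otimes_t$ denotes the associated twisted tensor product.
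\item The derived $\infty$-category of left modules over a chain algebra $R$ is $\Mod(R)$. Restriction of scalars along $\alpha$ is $\alpha^*$.
\item If $A$ is an abelian group, then $A[m]$ is its $m$-torsion subgroup.
\end{itemize}

\section{Unipotent automorphisms of chain coalgebras}\label{sec:algebra}

This section contains the algebra behind the periodicity theorem. We first replace an endomorphism of a chain algebra by an automorphism of finite order. We then show that compatible automorphisms of modules have finite order as well.

\subsection{The minimal bar construction}

\begin{defn}
A \emph{weighted coalgebra} is a connected chain coalgebra $C$ whose underlying graded coalgebra has a second grading $C=\bigoplus_{w\geq0}C^{(w)}$, such that $C^{(0)}=\F$ and the differential does not increase the weight $w$. It has \emph{slope} $b\geq1$ if each $C^{(w)}$ is concentrated in degrees at least $bw$. A linear map \emph{lowers weight by $m$} if it sends weight $w$ into the sum of the weights at most $w-m$.
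\end{defn}

\begin{defn}
A \emph{unipotent system} $(C,R,t,\alpha)$ consists of a weighted coalgebra $C$, an augmented chain algebra $R$, a twisting cochain $t:C\to R$, and automorphisms of $C$ and of $R$, both denoted $\alpha$, such that
\begin{enumerate}
\item $t$ is \emph{acyclic}, i.e., the natural map $R\otimes_tC\otimes_tM\to M$ is a quasi-isomorphism for every non-negatively graded $R$-module $M$;
\item $t\alpha=\alpha t$; and
\item $\alpha-1$ lowers weight by $1$ on $C$.
\end{enumerate}
The system has \emph{period} $n$ if $\alpha^n=1$ on $C$ and on $R$.
\end{defn}

\begin{prop}\label{prop:minimal}
Let $A$ be an augmented chain algebra such that $\overline{H_*A}$ is concentrated in degrees $c,\dots,d$, where $c\geq1$. Let $f$ be an endomorphism of $A$ that induces the identity on homology. There exist a unipotent system $(C,\Om C,t,\alpha)$ of slope $c+1$ and a quasi-isomorphism of augmented chain algebras $\rho:\Om C\to A$ such that $\rho\alpha$ is homotopic to $f\rho$. The system has period $n$ for every power $n$ of $\ell$ with $(c+1)n\geq d$.
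\end{prop}

\begin{proof}
Put $H=H_*A$, and let $C$ be the tensor coalgebra on $s\overline H$, weighted by word length. By Kadeishvili's theorem, there are a differential on $C$ that lowers word length and a quasi-isomorphism $\rho:\Om C\to A$. Since $A_\infty$-quasi-isomorphisms are invertible up to homotopy, there is a chain coalgebra map $\alpha:C\to C$ with linear part $H_*f$ such that $\rho\circ\Om\alpha$ is homotopic to $f\rho$ \cite{kadeishvili,lefevre}. The universal twisting cochain $t:C\to\Om C$ is acyclic. The linear part of $\alpha$ is the identity, so $\alpha-1$ lowers weight by $1$, and $\alpha$ is invertible.

If $n$ is a power of $\ell$, then $\alpha^n-1=(\alpha-1)^n$ lowers weight by $n$. The coalgebra maps $\alpha^n$ and $1$ therefore have the same projection to $s\overline H$ on words of length at most $n$. A longer word has degree at least $(c+1)(n+1)>d+1$, so both projections vanish on it. A map into a tensor coalgebra is determined by its projection to the cogenerators, whence $\alpha^n=1$.
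\end{proof}

\subsection{Tensor products and wreath products}

Let $\pi$ be a finite group acting on a finite set $I$. For any chain algebra $R$, put
$$R_{I,\pi}=\big(R\otimes(R^{op})^{\otimes I}\big)\rtimes\pi,$$
where $\pi$ permutes the factors indexed by $I$.

\begin{lem}\label{lem:wreath}
Let $(C,R,t,\alpha)$ be a unipotent system of slope $b$ and period $n$. Then $R_{I,\pi}$, with the automorphism induced by $\alpha$, belongs to a unipotent system of period $n$. Its slope can be taken to be $b$ if $\pi$ is trivial, and $1$ in general.
\end{lem}

\begin{proof}
Let $C'=C\otimes(C^{op})^{\otimes I}$, with the total weight, and let $R'=R\otimes(R^{op})^{\otimes I}$. The twisting cochains of the factors add up to a $\pi$-equivariant twisting cochain $t':C'\to R'$. It is acyclic, because $R'\otimes_{t'}C'\otimes_{t'}R'$ is the tensor product of the corresponding bimodule resolutions of the factors. As $\alpha$ is the identity modulo lower weight on each factor, the same is true on $C'$. This settles the case of a trivial group.

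In general, let $C''$ be the normalized bar complex of $\pi$ with coefficients in $C'$. It is spanned by elements $[g_1|\cdots|g_p]\otimes x$ and carries the Alexander--Whitney comultiplication
$$[g_1|\cdots|g_p]\otimes x\longmapsto\sum_{i=0}^p\pm\big([g_1|\cdots|g_i]\otimes g_{i+1}\cdots g_px'\big)\otimes\big([g_{i+1}|\cdots|g_p]\otimes x''\big),$$
where $\Delta x=x'\otimes x''$. Give such an element the weight of $x$ plus $p$, and let $\alpha$ act through $x$.

Define $t'':C''\to R_{I,\pi}$ by $t''([\,]\otimes x)=t'(x)$ and $t''([g]\otimes1)=1-g$, and let $t''$ vanish on the remaining summands. The twisting cochain identity needs checking only on $[g|h]\otimes1$ and on $[g]\otimes x$. There it reduces to the identities
\begin{align*}
(g-1)(h-1)&=(gh-1)-(g-1)-(h-1),\\
(g-1)t'(x)-t'(gx)(g-1)&=t'(gx)-t'(x).
\end{align*}
Finally, filter $R_{I,\pi}\otimes_{t''}C''\otimes_{t''}M$ by $p$. The associated graded complex is a sum of copies of $R'\otimes_{t'}C'\otimes_{t'}M$, and the $E^1$-term is the bar resolution of the $\F\pi$-module $H_*M$. Hence $t''$ is acyclic.
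\end{proof}

\subsection{Periodicity for modules}

Given a morphism $\mu:M\to\alpha^*M$ in $\Mod(R)$, we write $\mu^{(n)}:M\to(\alpha^n)^*M$ for its $n$-fold iterate. If $\alpha^n=1$, then $\mu^{(n)}$ is an endomorphism of $M$.

\begin{prop}\label{prop:module}
Let $(C,R,t,\alpha)$ be a unipotent system of slope $b$ and period $n$, where $n$ is a power of $\ell$. Let $M$ be an $R$-module with homology concentrated in degrees $0,\dots,D$, and let $\mu:M\to\alpha^*M$ induce the identity on homology. If $bn>D$, then $\mu^{(n)}$ is homotopic to the identity.
\end{prop}

\begin{proof}
We may assume that $M$ is cofibrant and non-negatively graded. Then $\mu$ is represented by a chain map $M\to M$ with $\mu(rm)=\alpha(r)\mu(m)$, and $\alpha\otimes\mu$ is a chain endomorphism of $C\otimes_tM$.

Choose a strong deformation retraction of the complex $M$ onto $H_*M$, with inclusion $i$ and projection $p$, and tensor it with $C$. The twisting term in the differential of $C\otimes_tM$ is a map of graded $C$-comodules, and it lowers weight by $1$. The Basic Perturbation Lemma \cite{brown} therefore yields a differential on $N=C\otimes H_*M$ and chain maps of comodules
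$$i_\infty:N\to C\otimes_tM,\qquad p_\infty:C\otimes_tM\to N.$$
They satisfy $p_\infty i_\infty=1$, and $i_\infty p_\infty$ is homotopic to $1$ through a comodule homotopy. Modulo lower weight, they agree with $1\otimes i$ and $1\otimes p$.

Put $\tilde\mu=p_\infty(\alpha\otimes\mu)i_\infty$. Modulo lower weight, $\tilde\mu$ agrees with $1\otimes p\mu i$, which is the identity. It follows that
$$\tilde\mu^n-1=(\tilde\mu-1)^n$$
lowers weight by $n$. Since $\alpha^n=1$, this map is an endomorphism of the cofree comodule $N$, so it is determined by its composite with the projection $N\to H_*M$. That composite vanishes in weights less than $n$. It also vanishes in weights at least $n$, because these lie in degrees at least $bn>D$. Thus $\tilde\mu^n=1$.

On the other hand, inserting the homotopy between $i_\infty p_\infty$ and $1$ shows that $\tilde\mu^n$ is homotopic to $p_\infty(1\otimes\mu^n)i_\infty$. The resulting homotopy is a comodule map, again because $\alpha^n=1$. Hence $1\otimes\mu^n$ is homotopic to the identity of the comodule $C\otimes_tM$. Applying $R\otimes_t-$ and using the acyclicity of $t$ completes the proof.
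\end{proof}

\section{Multiplicative structure on homotopy coincidence spaces}\label{sec:coinc}

We now apply Section \ref{sec:algebra} to the chain algebra of a loop space, in order to prove the following theorem.

\begin{thm}\label{thm:period}
Let $Y$ be a simply connected space such that $\overline{H_*\Om Y}$ is concentrated in degrees $c,\dots,d$, where $c\geq1$. Let $\sigma:Y\to Y$ induce the identity on $H_*\Om Y$, and let $n$ be a power of $\ell$. If $(c+1)n>2d$, then for all maps $g,h:X\to Y$ there is an isomorphism of graded $H^*X$-algebras
$$H^*\op E_{g,h}\cong H^*\op E_{g,\sigma^nh}.$$
If $n>\ell d$, then this isomorphism commutes with the Steenrod operations.
\end{thm}

\begin{ex}\label{ex:circle}
Let $Y=K(\Z,2)$, so that $c=d=1$, and let $\sigma$ be multiplication by an integer $u>1$ congruent to $1$ modulo $\ell$. Then $\Fix(\sigma^n)\simeq B\Z/(u^n-1)$, while $\op LY\simeq S^1\times\mathbb CP^\infty$. For $\ell=2$, $u=3$ and $n=1$ the cohomology rings differ, so the inequality $(c+1)n>2d$ has to be strict. When the rings do agree, the cochain algebras are still inequivalent: that of $\op LY$ is formal, and that of a cyclic $\ell$-group of order greater than $2$ is not.
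\end{ex}

The plan of the proof is to identify pullback along $\sigma^n$ with the identity functor on local systems of chain complexes, compatibly with tensor products of few factors. Cup products and Steenrod operations involve only such tensor products.

\subsection{Local systems}

For a space $X$, let $\op D(X)=\Fun(X,\Mod(\F))$ be the $\infty$-category of local systems of chain complexes on $X$, with the pointwise tensor product. Pullback along a map $p$ is symmetric monoidal. It has a left adjoint $p_!$ and a right adjoint $p_*$, both of which commute with base change. For a fibration $p$, the local systems $p_!\F$ and $p_*\F$ are formed by the chains and the cochains on the fibers.

We use the following standard facts of Morita theory \cite[\S4.8]{lurie}. Here $\Fun$ denotes $\F$-linear, colimit-preserving functors.
\begin{itemize}
\item If $Y$ is pointed and connected, then $\op D(Y)\simeq\Mod(C_*\Om Y)$. Pullback along a pointed self-map corresponds to restriction of scalars.
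\item For chain algebras $A$ and $B$, there are natural equivalences
$$\Mod(A)\otimes\Mod(B)\simeq\Mod(A\otimes B),$$
$$\Fun(\Mod(A),\Mod(B))\simeq\Mod(B\otimes A^{op}).$$
\end{itemize}
Consequently, for a finite group $\pi$ acting on a finite set $I$, there is an equivalence
\begin{equation}\label{eqn:morita}
\Fun\big(\Mod(R)^{\otimes I},\Mod(R)\big)^{h\pi}\simeq\Mod(R_{I,\pi}),
\end{equation}
natural with respect to automorphisms of $R$.

\subsection{Multiplicative trivializations}

The $I$-fold tensor product of local systems on $Y$ is an object $\bigotimes_I$ of $\Fun(\op D(Y)^{\otimes I},\op D(Y))^{h\pi}$.

\begin{defn}
Let $\tau$ be a self-map of $Y$. A \emph{trivialization} of $\tau$ is an equivalence $\eta:Id\to\tau^*$ in $\Fun(\op D(Y),\op D(Y))$ that is the identity on the constant local system $\F$. It is \emph{$(I,\pi)$-multiplicative} if the two natural transformations
$$\eta_{\bigotimes M_i},\ \bigotimes\eta_{M_i}:\ \bigotimes_{i\in I}M_i\longrightarrow\tau^*\Big(\bigotimes_{i\in I}M_i\Big)\simeq\bigotimes_{i\in I}\tau^*M_i$$
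are homotopic as morphisms of $\Fun(\op D(Y)^{\otimes I},\op D(Y))^{h\pi}$.
\end{defn}

We need two cases. In the \emph{binary} case, $I$ has two elements and $\pi$ is trivial. In the \emph{cyclic} case, $\pi=\Z/\ell$ acts on $I=\Z/\ell$ by translation.

\begin{prop}\label{prop:triv}
Under the hypotheses of Theorem \ref{thm:period}, if $(c+1)n>2d$, then $\sigma^n$ has a trivialization that is multiplicative in the binary case. If $n>\ell d$, then the same trivialization is also multiplicative in the cyclic case.
\end{prop}

\begin{proof}
We may assume that $\sigma$ is pointed. Apply Proposition \ref{prop:minimal} to $A=C_*\Om Y$, and put $R=\Om C$. We obtain an equivalence $\op D(Y)\simeq\Mod(R)$ and a natural equivalence identifying $\sigma^*$ with $\alpha^*$. After multiplying the latter by a scalar, we may assume that it is the identity on the trivial module $\F$. Since $\alpha^n=1$, the identity transformation of the functor $(\alpha^n)^*=Id$ provides a trivialization $\eta$ of $\sigma^n$.

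Let $M$ be the $R_{I,\pi}$-module that corresponds to $\bigotimes_I$ under (\ref{eqn:morita}). Conjugation by $\sigma^*$ on the left side of (\ref{eqn:morita}) corresponds to restriction along the automorphism $\alpha$ of $R_{I,\pi}$. The symmetric monoidal structure of $\sigma^*$ is therefore an equivalence $\mu:M\to\alpha^*M$, and that of $(\sigma^n)^*$ is $\mu^{(n)}$. Both $\eta$ and its $I$-fold tensor power are identity transformations in this model. Hence $\eta$ is $(I,\pi)$-multiplicative if and only if $\mu^{(n)}$ is homotopic to the identity of $M$.

As a complex, $M$ is the value of $\bigotimes_I$ on the family $(R,\dots,R)$. Its homology is thus a free right module of rank one over $(H_*\Om Y)^{\otimes I}$, and is concentrated in degrees $0,\dots,|I|d$. The map $H_*\mu$ is linear for this right action, because $\alpha$ is the identity on $H_*R$. Since $H_0\Om Y=\F$, it follows that $H_*\mu$ is multiplication by a scalar. This scalar is the effect of $\mu$ on
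$$M\otimes^{\mathbb L}_{R^{\otimes I}}\F=\textstyle\bigotimes_I(\F,\dots,\F)=\F,$$
so it equals $1$.

Lemma \ref{lem:wreath} now allows us to apply Proposition \ref{prop:module} to $\mu$. We take $b=c+1$ and $D=2d$ in the binary case, and $b=1$ and $D=\ell d$ in the cyclic case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
Put $\tau=\sigma^n$, and let $\eta$ be as in Proposition \ref{prop:triv}. Let $p:Y^{[0,1]}\to Y\times Y$ be the path fibration, and let $\op A=p_*\F$, a commutative algebra in $\op D(Y\times Y)=\Fun(Y,\op D(Y))$. Applying $\eta$ in the second variable gives an equivalence
$$\varphi:\op A\to(Id\times\tau)^*\op A.$$
By naturality of $\eta$, the map $\varphi$ commutes with the unit $\F\to\op A$. For the same reason, the $\pi$-equivariant multiplication $m:\op A^{\otimes I}\to\op A$ satisfies
$$\varphi\circ m\simeq(Id\times\tau)^*m\circ\eta_{\op A^{\otimes I}}.$$
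If $\eta$ is $(I,\pi)$-multiplicative, then we may replace $\eta_{\op A^{\otimes I}}$ by $\varphi^{\otimes I}$. So $\varphi$ commutes with the $I$-fold multiplication, up to a $\pi$-equivariant homotopy.

Pull back along $(g,h):X\to Y\times Y$ and take global sections, which is a lax symmetric monoidal functor. By base change, we obtain a unital equivalence of $C^*X$-modules
$$C^*\op E_{g,h}\xrightarrow{\simeq}C^*\op E_{g,\tau h}$$
that commutes up to homotopy with the structure maps $((C^*)^{\otimes I})_{h\pi}\to C^*$. In the binary case these maps define the cup product. In the cyclic case they define the Steenrod operations, including the Bockstein \cite{may}.
\end{proof}

\section{Finite groups of Lie type}\label{sec:lie}

Throughout this section, $\bG$ is a split connected reductive group scheme over $\Z$. We write $G$ for the standard compact form of $\bG(\mathbb C)$, $T$ for its maximal torus, and $Y$ for the $\ell$-completion of $BG$. The space $Y$ is simply connected, $H_*\Om Y=H_*G$, and $H^*\op LY=H^*\op LBG$.

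We recall two results. First, for each $u\in\Z_\ell^\times$ there is a self-equivalence $\psi^u$ of $Y$ extending multiplication by $u$ on the completion of $BT$, and $\psi^u\psi^v\simeq\psi^{uv}$ \cite{agmv,ag}. Second, let $q$ be a prime power prime to $\ell$, and let $\gamma$ be a graph automorphism, possibly trivial. If ${}^\gamma\bG(\F_q)$ is the corresponding finite group of Lie type, then there is a mod $\ell$ homology equivalence
\begin{equation}\label{eqn:friedlander}
B\,{}^\gamma\bG(\F_q)\longrightarrow\Fix(\gamma\psi^q).
\end{equation}
The analogous statement holds for every Steinberg endomorphism; see \cite[Theorem 12.2]{friedlander} and \cite[Theorem 3.1]{bmo}.

\subsection{The comparison of rings}

\begin{thm}\label{thm:lie}
Let $n$ be a power of $\ell$ with $n>\dim G$. If $G$ is simply connected, assume only that $2n>\dim G$. Let $q$ and $q'$ be prime powers prime to $\ell$.
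\begin{enumerate}
\item If $q\equiv q'\bmod\hat\ell n$, then $H^*B\,{}^\gamma\bG(\F_q)\cong H^*B\,{}^\gamma\bG(\F_{q'})$ as $H^*BG$-algebras.
\item If $q\equiv1\bmod\hat\ell n$, then $H^*B\bG(\F_q)\cong H^*\op LBG$ as $H^*BG$-algebras.
\end{enumerate}
If $n>\ell\dim G$, then these isomorphisms commute with the Steenrod operations.
\end{thm}

\begin{ex}
For $E_8$, of dimension $248$, the torsion primes are $2$, $3$ and $5$. The ring $H^*BE_8(\F_q)$ depends only on $q$ modulo $2^9$, $3^6$ and $5^4$, respectively. For the residue $1$, it is isomorphic to $H^*\op LBE_8$.
\end{ex}

To apply Theorem \ref{thm:period}, we need to know how the Adams operations act on $H_*G$.

\begin{lem}\label{lem:adams}
If $u\equiv1\bmod\ell$, then $\Om\psi^u$ induces the identity on $H^*G$.
\end{lem}

\begin{proof}
After completion, $\psi^u$ induces a self-map of the fibration $T\to G\to G/T$. It acts by $u$ on $H^1(T;\Z_\ell)$. It acts by $u^i$ on $H^{2i}(G/T;\Z_\ell)$, since $H^*(G/T;\Z_\ell)$ is torsion-free and is rationally generated in degree $2$. It therefore acts trivially on the term $E_2=H^*(G/T)\otimes\Lambda(H^1T)$ of the Serre spectral sequence.

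By the structure theorem of Kac \cite{kac}, the algebra $E_3$ is generated by its classes of exterior degree $0$ and $1$. These are permanent cycles, so $H^*G$ is generated by their representatives. If $x$ is such a representative, then $(\Om\psi^u)^*x-x$ has smaller exterior degree than $x$. But $H^*(G/T)$ is even, so exterior degree and total degree have the same parity. The exterior degree therefore drops by at least $2$, and the difference vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
Every element of $1+\hat\ell n\Z_\ell$ is the $n$th power of an element of $1+\hat\ell\Z_\ell$. In case (1), write $q'=u^nq$ with $u\in1+\hat\ell\Z_\ell$, so that $\gamma\psi^{q'}\simeq(\psi^u)^n\gamma\psi^q$. By Lemma \ref{lem:adams}, Theorem \ref{thm:period} applies to $\sigma=\psi^u$, $g=Id$ and $h=\gamma\psi^q$. Here $d=\dim G$, and we take $c=3$ if $G$ is simply connected and $c=1$ otherwise. We conclude by (\ref{eqn:friedlander}). In case (2), write $q=u^n$ and take $g=h=Id$.
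\end{proof}

\begin{cor}\label{cor:finite}
Let $Y$ be the classifying space of a connected $\ell$-compact group. As $\beta$ ranges over the self-equivalences of $Y$, the unstable algebras $H^*\Fix(\beta)$ fall into finitely many isomorphism classes. In particular, this holds for the cohomology algebras of all finite groups of Lie type with a given root datum, in characteristics other than $\ell$.
\end{cor}

\begin{proof}
The group $O$ of homotopy classes of self-equivalences of $Y$ is the outer automorphism group of a $\Z_\ell$-root datum \cite{agmv,ag}, so it is a compact $\ell$-adic Lie group. The kernel $O'$ of its action on the finite group $H_*\Om Y$ has finite index, and is therefore open. Choose a power $n$ of $\ell$ greater than $\ell d$, where $d$ is the top degree of $H_*\Om Y$. The set of $n$th powers of elements of $O'$ contains an open subgroup $O''$. By Theorem \ref{thm:period}, the isomorphism class of $H^*\Fix(\beta)$ depends only on the coset $O''\beta$.
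\end{proof}

\subsection{The additive comparison}

If products are ignored, then the rank of $G$ can take the place of its dimension.

\begin{thm}\label{thm:additive}
Let $G$ have rank $r\geq1$, and suppose that $q\equiv1\bmod\ell^k$, where $\ell^{k+1}/\hat\ell>r$. Then $H^*B\bG(\F_q)$ and $H^*\op LBG$ are isomorphic $H^*BG$-modules.
\end{thm}

The proof rests on a comparison of lattices with their finite quotients, by means of the classical notion of a polynomial function on an abelian group.

\begin{lem}\label{lem:poly}
Let a finite $\ell$-group $\pi$ act on a lattice $L$ of rank $r$, and let $m>r$ be a power of $\ell$. Then some class in $H^r(L/mL\rtimes\pi)$ restricts to a generator of $H^r(L)$.
\end{lem}

\begin{proof}
Let $P^j$ be the space of normalized cochains $L^j\to\F$ that are killed by every product of $r+1$ difference operators. These spaces form a $\pi$-stable subcomplex $P^*$ of $C^*L$. In coordinates, $P^j$ has a basis of products of binomial coefficients of total degree at most $r$. By Vandermonde's identity, $P^*$ is the part of weight at most $r$ in the cobar construction on the coalgebra dual to $\F[t_1,\dots,t_r]$. Its cohomology is therefore the exterior algebra on the linear functions, and $P^*\to C^*L$ is a quasi-isomorphism.

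If $z$ is a translation operator, then $z^m-1=(z-1)^m$ kills $P^*$. Thus $P^*\subset C^*(L/mL)$, and it follows that $H^*(L/mL\rtimes\pi)\to H^*(L\rtimes\pi)$ is surjective. The target is the $\pi$-equivariant cohomology of the torus $(L\otimes\mathbb R)/L$, on which $\pi$ preserves the mod $\ell$ orientation. The equivariant Thom class of the origin restricts to a generator of $H^r(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:additive}]
Call a map $p:P\to B$ \emph{split} if the counit $p_!\F\to\F$ has a section in $\op D(B)$. A composite of split maps is split, and if a composite $P'\to P\to B$ is split, then so is $P\to B$.

Let $\pi$ be a Sylow $\ell$-subgroup of the Weyl group, and let $N_\ell$ be its preimage in the normalizer of $T$. The integral points of the normalizer form an extension of the Weyl group by $T[2]$. Let $U$ be a Sylow $\ell$-subgroup of the preimage of $\pi$ in this extension, and put $S=T[\ell^k]\cdot U$. We claim that each of the maps
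$$BS\longrightarrow BN_\ell\longrightarrow BG\longrightarrow Y$$
is split. The last map has an $\F$-acyclic fiber. The middle map is split by the fiberwise transfer \cite{bg}, since the Euler characteristic of $G/N_\ell$ is the index of $\pi$, which is prime to $\ell$.

The first map is a bundle, oriented mod $\ell$, whose fiber is the torus $T/T[\ell^k]$. Let $L$ be the fundamental group of this torus, and put $m=\ell^{k+1}/\hat\ell$. The group $L/mL\rtimes\pi$ is $S$ if $\ell$ is odd, and $S/T[2]$ if $\ell=2$. By Lemma \ref{lem:poly}, some class in $H^r(BS)$ is nonzero on the fiber. Fiberwise Poincar\'e duality turns this class into a section of the counit, which proves the claim.

The elements of $S$ are defined over the ring generated by the $\ell^k$th roots of unity, so they reduce to elements of $\bG(\F_q)$. The map $B\bG(\F_q)\to Y$ is constructed by lifting to the Witt vectors \cite{fm,friedlander}, so its restriction to $BS$ is the composite above. Hence $p:\Fix(\psi^q)\to Y$ is split. Let $\nu:\F\to p_!\F$ be a section of the counit.

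Let $e:\op LY\to Y$ be evaluation at the base point. Concatenation of paths is an action $\op LY\times_Y\Fix(\psi^q)\to\Fix(\psi^q)$ over $Y$. It gives a map
$$e_!\F\xrightarrow{1\otimes\nu}e_!\F\otimes p_!\F\longrightarrow p_!\F.$$
On each fiber this is multiplication by the class of a point in $H_0\Om Y$, so it is an equivalence. The theorem follows on applying $\Hom_{\op D(Y)}(-,\F)$.
\end{proof}

\subsection{The range of the comparison}

The next theorem, proved in the appendix, shows that no congruence independent of $G$ suffices. It also shows that the exponent $k$ in Theorem \ref{thm:additive} cannot be lowered by more than a bounded amount.

\begin{thm}\label{thm:lower}
Suppose that $q\equiv1\bmod\hat\ell$, and let $\ell^k$ be the largest power of $\ell$ dividing $q-1$. If $\bG=SL_{\ell^a}/\mu_\ell$ with $a\geq k+2$, then $H^*B\bG(\F_q)$ and $H^*\op LBG$ have different Poincar\'e series.
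\end{thm}

\section*{Appendix: Poles of Poincar\'e series}
\setcounter{thm}{0}
\setcounter{equation}{0}
\renewcommand{\thethm}{A.\arabic{thm}}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Theorem \ref{thm:lower} by computing the residues of the two Poincar\'e series at a suitable root of unity. The method adapts the localization technique of Quillen and Duflot \cite{quillen-spec,duflot}, which is used in \cite{bd} to study the pole at $1$.

Put $N=\ell^a$ and $\Gamma=\bG(\F_q)$. The center $Z$ of $G=SU(N)/\mu_\ell$ is cyclic of order $\ell^{a-1}$. The clock and shift matrices of the $a$ factors of $(\mathbb C^\ell)^{\otimes a}$ generate a Heisenberg subgroup of $SU(N)$. Together with $Z$, its image generates an abelian subgroup
$$C\cong Z\times\F^{2a}$$
of $G$. Let $E=C[\ell]$. By a \emph{complement} we mean a complement to $Z[\ell]$ in $E$. Schur's lemma and the Stone--von Neumann theorem give the following facts, which hold equally in $\bG(\overline\F_q)$.
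\begin{itemize}
\item The centralizer of $E$, and that of any complement, is $C$.
\item The normalizer of $E$, modulo $C$, is $W=Sp_{2a}(\F)$. It acts trivially on $Z$, and in the standard way on $C/Z$.
\end{itemize}
The Frobenius map $\phi$ of $\bG(\overline\F_q)$ acts on $C$ by the $q$th power. It therefore fixes $E$ and $W$ pointwise.

Let $K$ be either $G$ or $\Gamma$. Let $X$ be $G$ with the conjugation action in the first case, and a point in the second. Then $H^*_KX$ is $H^*\op LBG$ or $H^*B\Gamma$. Put $\epsilon=2$ if $\ell$ is odd and $\epsilon=1$ if $\ell=2$. Let $R_K$ be the part of $H^*BK$ in degrees divisible by $\epsilon$, and let $V_K$ be its variety over $\overline\F$. Scalars act on $V_K$, with weight $i$ on functions of degree $\epsilon i$.

We use the following results of Quillen \cite{quillen-spec}. The equivariant cohomology of a compact $K$-manifold is a finitely generated $R_K$-module. Every point of $V_K$ is the image of a point $v\in B\otimes\overline\F$, where $B$ is an elementary abelian $\ell$-subgroup and $v$ is \emph{generic}, i.e., comes from no proper subgroup of $B$. The pair $(B,v)$ is unique up to conjugacy.

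Let $m=N+1$, and let $\xi\in\overline\F$ have order $m$, so that $\F(\xi)$ has degree $2a$ over $\F$. Let $\zeta\in\mathbb C$ have order $\epsilon m$. Call a nonzero point of $V_K$ \emph{special} if $\xi$ fixes it. Call a finitely generated graded $R_K$-module \emph{negligible} if its support contains no special point.

\begin{lem}\label{lem:negligible}
The Poincar\'e series $P(M)$ of a negligible module $M$ has no pole at $\zeta$.
\end{lem}

\begin{proof}
We argue by induction on the dimension of the support, and may assume that $M=R_K/\mathfrak p$ for a homogeneous prime $\mathfrak p$. If the dimension is positive, then $\xi$ does not fix the support pointwise. So some homogeneous $f\notin\mathfrak p$ has degree not divisible by $\epsilon m$. Now use $P(M)=P(M/fM)/(1-t^{|f|})$.
\end{proof}

\begin{lem}\label{lem:special}
If a generic point $v\in B\otimes\overline\F$ has special image, then $B$ is geometrically conjugate to a complement, i.e., conjugate to one in $G$ or in $\bG(\overline\F_q)$, respectively.
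\end{lem}

\begin{proof}
Some $g\in N_K(B)$ satisfies $gv=\xi v$. As $v$ is generic, this makes $B$ a nonzero vector space over $\F(\xi)$, on which $g$ acts as $\xi$. Commutators in $SL_N$ define an alternating pairing $B\times B\to\mu_\ell$. Its radical $B_0$ has abelian preimage in $SL_N$.

The characters of this preimage that extend the tautological character of $\mu_\ell$ form an affine space over the dual of $B_0$. On this affine space $g$ has one fixed point, and all its other orbits have length $m>N$. So only one character occurs in the standard representation. Hence $B_0$ is central and is fixed by $g$, which forces $B_0=0$.

The pairing is thus nondegenerate, on a space of dimension at least $2a$. Since the standard representation has dimension $\ell^a$, the Stone--von Neumann theorem shows that $\dim B=2a$ and that $B$ is conjugate to a complement.
\end{proof}

Let $E_i$ run through representatives of the $K$-conjugacy classes of subgroups of $K$ that are geometrically conjugate to $E$. Put $C_i=C_K(E_i)$ and $W_i=N_K(E_i)/C_i$.

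By Lemma \ref{lem:special}, a point of $E_i\otimes\overline\F$ with special image is generic in a complement. Its stabilizer in $W_i$ is therefore trivial, and the trace from $R_{C_i}$ to $R_{C_i}^{W_i}$ does not vanish identically there. Traces annihilate higher cohomology. Consequently,
\begin{equation}\label{eqn:free}
H^j(W_i;M)\text{ is negligible for }j>0,
\end{equation}
whenever $M$ is a finitely generated graded $R_{C_i}$-module with a compatible action of $W_i$.

\begin{lem}\label{lem:local}
The kernel and the cokernel of the restriction map
$$H^*_KX\longrightarrow\bigoplus_i\big(H^*_{C_i}X^{E_i}\big)^{W_i}$$
are negligible.
\end{lem}

\begin{proof}
Choose a faithful unitary representation $K\to U(j)$ in which $Z[\ell]$ acts by scalars. For $G$, take the $\ell$th exterior power of $\mathbb C^N$. For $\Gamma$, induce a nontrivial character of $Z[\ell]$. Let $\op F$ be the quotient of $U(j)$ by the diagonal matrices of order dividing $\ell$. By the Leray--Hirsch theorem and faithfully flat descent, $H^*_KX$ is the equalizer of the two maps
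$$H^*_K(X\times\op F)\rightrightarrows H^*_K(X\times\op F\times\op F);$$
see \cite{quillen-spec}. The same holds for $C_i$ acting on the fixed sets of $E_i$, since $\op F^{E_i}$ is a nonempty disjoint union of products of manifolds of the same kind as $\op F$. It therefore suffices to prove the lemma with $X$ replaced by $X'=X\times\op F$ and by $X'=X\times\op F\times\op F$.

The isotropy groups of $X'$ are elementary abelian and contain $Z[\ell]$. If the variety of one of them has a special point in its image, then that group contains a conjugate of a complement. It is then conjugate to some $E_i$. The points with such isotropy form the closed submanifold
$$X''=\coprod_iK\times_{N_K(E_i)}(X')^{E_i},$$
and $H^*_K(X',X'')$ is negligible. To finish, apply (\ref{eqn:free}) to the spectral sequences of the extensions $C_i\to N_K(E_i)\to W_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
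Write $\sim$ for equality modulo rational functions that are regular at $\zeta$. For $M$ as in (\ref{eqn:free}) and an element $w\in W_i$ of order prime to $\ell$, let $\chi_M(w)$ be the graded Brauer character. We claim that
\begin{equation}\label{eqn:molien}
P(M^{W_i})\sim\frac1{|W_i|}\sum_w\chi_M(w),
\end{equation}
where $w$ runs over the elements of order prime to $\ell$. Indeed, by (\ref{eqn:free}) and Lemma \ref{lem:negligible}, the series $P(\Hom_{W_i}(L,M))$ is additive modulo $\sim$ on short exact sequences of finite $\F W_i$-modules $L$. For projective $L$ it is the inner product of Brauer characters. The projective modules span the Grothendieck group rationally, so the same formula holds for the trivial module.

If $K=G$, then there is only one class $E_i$, and $H^*_CX^E$ is the tensor product of $H^*BC$ with the functions on $C$.

If $K=\Gamma$, then by the Lang--Steinberg theorem the $\Gamma$-classes of embeddings $E\to\Gamma$ geometrically conjugate to the standard one form the set
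$$Q=C/(\phi-1)C\cong\Z/\ell^k\times\F^{2a}.$$
Each such embedding has centralizer isomorphic to $C^\phi=Z[\ell^k]\times\F^{2a}$. The group $W$ acts on $Q$ by affine maps, with the natural linear parts. The orbits correspond to the $E_i$, and the stabilizers are the $W_i$.

An element $w$ of order prime to $\ell$ stabilizes some complement. Its graded Brauer characters on $H^*BC$ and on $H^*BC^\phi$ are therefore both equal to
$$T_w=\frac{\det(1+tw)}{(1-t)\det(1-t^2w)}\quad(\ell\text{ odd}),\qquad T_w=\frac1{(1-t)\det(1-tw)}\quad(\ell=2).$$
The determinants are formed with the Brauer lifts of the eigenvalues of $w$ on $\F^{2a}$. Lemma \ref{lem:local} and (\ref{eqn:molien}) now give
$$P(H^*\op LBG)\sim\frac1{|W|}\sum_w|C^w|\,T_w,\qquad P(H^*B\Gamma)\sim\frac1{|W|}\sum_w|Q^w|\,T_w.$$

The series $T_w$ can have a pole at $\zeta$ only if $\zeta^{-\epsilon}$ is the lift of an eigenvalue of $w$. Such elements exist, since the norm one subgroup of $\F(\xi)$ over its subfield of degree $a$ is cyclic of order $m$ and embeds in $W$. They act irreducibly on $\F^{2a}$, and they all have the same eigenvalues, hence the same series $T_w$. This series has a simple pole at $\zeta$. For odd $\ell$ the numerator does not vanish there, because $m$ is even and so $(-\zeta)^m=-1$.

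For each such $w$, we have $|C^w|=|Z|=\ell^{a-1}$. As $w$ has order prime to $\ell$, it has a fixed point in $Q$, and so $|Q^w|=\ell^k$. Both Poincar\'e series thus have a simple pole at $\zeta$, and the ratio of the residues is $\ell^{a-1-k}>1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ag} K.~K.~S. Andersen and J.~Grodal, \emph{The classification of 2-compact groups}, J. Amer. Math. Soc. \textbf{22} (2009), 387--436.

\bibitem{agmv} K.~K.~S. Andersen, J.~Grodal, J.~M. M\o ller and A.~Viruel, \emph{The classification of $p$-compact groups for $p$ odd}, Ann. of Math. (2) \textbf{167} (2008), 95--210.

\bibitem{bg} J.~C. Becker and D.~H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem{bd} M.~Blumstein and J.~Duflot, \emph{A degree formula for equivariant cohomology rings}, arXiv:2202.07095.

\bibitem{bmo} C.~Broto, J.~M. M\o ller and B.~Oliver, \emph{Equivalences between fusion systems of finite groups of Lie type}, J. Amer. Math. Soc. \textbf{25} (2012), 1--20.

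\bibitem{brown} R.~Brown, \emph{The twisted Eilenberg--Zilber theorem}, Simposio di Topologia (Messina, 1964), Oderisi, Gubbio, 1965, 33--37.

\bibitem{duflot} J.~Duflot, \emph{Localization of equivariant cohomology rings}, Trans. Amer. Math. Soc. \textbf{284} (1984), 91--105.

\bibitem{friedlander} E.~M. Friedlander, \emph{\'Etale homotopy of simplicial schemes}, Ann. of Math. Studies 104, Princeton University Press, 1982.

\bibitem{fm} E.~M. Friedlander and G.~Mislin, \emph{Cohomology of classifying spaces of complex Lie groups and related discrete groups}, Comment. Math. Helv. \textbf{59} (1984), 347--361.

\bibitem{gl} J.~Grodal and A.~Lahtinen, \emph{String topology of finite groups of Lie type}, arXiv:2003.07852.

\bibitem{hps} K.~Hess, P.-E. Parent and J.~Scott, \emph{CoHochschild homology of chain coalgebras}, J. Pure Appl. Algebra \textbf{213} (2009), 536--556.

\bibitem{kac} V.~G. Kac, \emph{Torsion in cohomology of compact Lie groups and Chow rings of reductive algebraic groups}, Invent. Math. \textbf{80} (1985), 69--79.

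\bibitem{kadeishvili} T.~V. Kadeishvili, \emph{On the homology theory of fibre spaces}, Russian Math. Surveys \textbf{35} (1980), no.~3, 231--238.

\bibitem{kameko} M.~Kameko, \emph{Finite Chevalley groups and loop groups}, preprint, 2008; see also \emph{On the cohomology of finite Chevalley groups and free loop spaces}, RIMS K\^oky\^uroku \textbf{1581} (2008).

\bibitem{kk} D.~Kishimoto and A.~Kono, \emph{On the cohomology of free and twisted loop spaces}, J. Pure Appl. Algebra \textbf{214} (2010), 646--653.

\bibitem{lefevre} K.~Lef\`evre-Hasegawa, \emph{Sur les $A_\infty$-cat\'egories}, thesis, Universit\'e Paris 7, 2003, arXiv:math/0310337.

\bibitem{lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{may} J.~P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970, 153--231.

\bibitem{quillen-spec} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring. I, II}, Ann. of Math. (2) \textbf{94} (1971), 549--602.

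\bibitem{quillen-gl} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972), 552--586.

\bibitem{tezuka} M.~Tezuka, \emph{On the cohomology of finite Chevalley groups and free loop spaces of classifying spaces}, RIMS K\^oky\^uroku \textbf{1057} (1998).

\end{thebibliography}
\end{document}
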